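\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cU}{\mathcal U}
\newcommand{\II}{\mathrm{II}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Fast growth of the number of minimal surfaces]{Robust minimal foliations and fast growth of the number of minimal surfaces in negative curvature}
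\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented hyperbolic $3$-manifold which fibers over the circle and has first Betti number at least $2$. We construct an open set $\cU$ of negatively curved metrics on $M$ in which a generic metric has, for infinitely many genera, more embedded stable minimal surfaces in a single isotopy class than any prescribed function of the genus. The same holds at every parameter of a generic family in $\cU$.

Every metric of $\cU$ has a smooth foliation by minimal surfaces, and a dense subset of $\cU$ consists of metrics with a fibration by minimal surfaces. This gives a robust positive answer to a question of Hass. The main tool is an extension of Moser's stability theorem for minimal foliations from tori to arbitrary closed manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and statement of the main results}

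Throughout, $M$ is a closed, connected, oriented manifold of dimension $n\ge 3$. All objects are smooth and all function spaces carry the $C^\infty$-topology. A property is \emph{generic} in an open set if it holds on a countable intersection of open and dense subsets.

In negative curvature, a nontrivial free homotopy class of loops contains exactly one closed geodesic. For surfaces in a negatively curved $3$-manifold, existence survives: every incompressible surface is homotopic to a stable minimal one \cite{SY,SU}. Uniqueness does not. Anderson \cite{An} found a quasi-Fuchsian manifold with several such surfaces, and Huang and Wang \cite{HW1,HW2} found, for each $N$, a quasi-Fuchsian manifold with at least $N$ of them. Accordingly, the counting theorems of Kahn--Markovi\'c \cite{KM} and Calegari--Marques--Neves \cite{CMN} deal with homotopy classes rather than with the minimal surfaces themselves; see the survey \cite{La}.

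To count the surfaces, call a closed, connected, embedded, two-sided minimal hypersurface \emph{strictly stable} if the first eigenvalue of its Jacobi operator is positive. Given a metric $g$, let $N_g(A)$ be the number of those with area at most $A$. When $n=3$, let $m_g(\gamma)$ be the supremum of the cardinalities of the sets of pairwise isotopic, incompressible, strictly stable minimal surfaces of genus $\gamma$. For a generic negatively curved metric on a $3$-manifold, both numbers are finite \cite{Sh,Wh}.

\begin{problem}\label{pb1}
For a generic negatively curved metric $g$ on a closed $3$-manifold, does $m_g(\gamma)$ grow at most exponentially? Does it obey any bound prescribed in advance?
\end{problem}

The formulation is ours. It is the counterpart for minimal surfaces of the problem of Smale and Arnold on the number of periodic points of a generic diffeomorphism, for which we refer to \cite{Ka,As,Be}. The examples above do not decide it, since they are not compact and the metric changes with $N$. Our first result is a negative answer. We denote by $\B^k$ the closed unit ball of $\R^k$, so that $k=0$ corresponds to single metrics.

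\begin{theo}\label{thmA}
Let $M$ be a hyperbolic $3$-manifold which fibers over the circle and satisfies $b_1(M)\ge 2$. There is a nonempty open set $\cU$ of metrics of negative sectional curvature on $M$ with the following property. For every sequence $(a_\gamma)_\gamma$ of positive integers and every $k\ge0$, a generic smooth family $(g_p)_{p\in\B^k}$ of metrics in $\cU$ satisfies
\begin{equation}\tag{$\star$}
\min_{p\in \B^k} m_{g_p}(\gamma)\ge a_\gamma\quad\text{for infinitely many }\gamma .
\end{equation}
\end{theo}

By Agol's theorem \cite{Ag}, every closed hyperbolic $3$-manifold has a finite cover to which this applies.

A small perturbation can create arbitrarily many minimal surfaces of the same genus as soon as a continuum of them is available. So we look for \emph{minimal fibrations}, that is, fibrations $M\to\R/\Z$ all of whose fibers are minimal. By Sullivan \cite{Su}, every fibration is minimal for some metric. Anderson \cite{An} conjectured that this metric is never hyperbolic, and Hass \cite{Has} and Huang--Wang \cite{HW2} found obstructions coming from short geodesics. Hass's paper ends with the following question.

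\begin{problem}[Hass {\cite[Question 3]{Has}}]\label{pb2}
Does some closed negatively curved $3$-manifold have a minimal fibration?
\end{problem}

Theorem \ref{thmA} requires much more than one example. A minimal fibration is an infinitely degenerate object, and we need it for a dense subset of an open set of metrics.

\begin{theo}\label{thmB}
The open set $\cU$ of Theorem \ref{thmA} can be chosen so that:
\begin{enumerate}
\item every $g\in\cU$ has a smooth foliation by minimal surfaces, all of whose leaves are dense;
\item the metrics which have a minimal fibration are dense in $\cU$.
\end{enumerate}
\end{theo}

The persistent minimal foliations constructed in negative curvature by Gromov \cite{Gr} and Lowe \cite{Lo} live on the Grassmann bundle of $M$. Those of Theorem \ref{thmB} foliate $M$ itself, and they persist for an arithmetic reason.

\begin{definition}
A closed, nowhere vanishing $1$-form $\omega$ is \emph{$g$-minimal} if the leaves of $\ker\omega$ are minimal for $g$. It is \emph{Diophantine} if the ratio $\alpha$ of two of its periods satisfies, for some $c>0$ and some integer $\tau\ge1$,
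\[
\mathrm{dist}(j\alpha,\Z)\ge c\,|j|^{-\tau}\quad\text{for all } j\in\Z\setminus\{0\}.
\]
\end{definition}

\begin{theo}\label{thmC}
Let $M$ have any dimension $n\ge 3$ and let $\omega$ be a Diophantine $g_0$-minimal form. There are a neighborhood $\cU$ of $g_0$ and a smooth map $g\in\cU\mapsto f_g\in C^\infty(M)$, with $f_{g_0}=0$, such that $\omega+df_g$ is $g$-minimal. Moreover $\omega+df_g$ is the pull-back of $\omega$ by a diffeomorphism isotopic to the identity.
\end{theo}

For tori this is the stability theorem of Moser \cite{Mo}, which Nguyen \cite{Ng} recently extended to affine foliations of tori of any codimension. On a general manifold the leaves can have infinite topology, and no torus action is available to expand functions in Fourier series. We use instead the spectral decomposition of a single transverse flow. Minimality makes this flow volume preserving, and it brings each leaf back to itself at the times which are periods of $\omega$.

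Theorem \ref{thmC} also determines the manifolds on which minimal fibrations are locally dense.

\begin{coro}\label{corD}
The following are equivalent:
\begin{enumerate}
\item $M$ fibers over the circle and $b_1(M)\ge2$;
\item every metric in some nonempty open set has a minimal form;
\item the metrics with a minimal fibration are dense in some nonempty open set.
\end{enumerate}
When they hold, there is a nonempty open set of metrics in which, for any sequence $(a_\ell)_\ell$ of positive integers and any $k\ge 0$, a generic family satisfies $\min_{p\in\B^k}N_{g_p}(\ell)\ge a_\ell$ for infinitely many integers $\ell$.
\end{coro}

In Section \ref{sec1} we show that the conclusion of Theorem \ref{thmC} implies fast growth. Section \ref{sec2} provides a negatively curved starting point, built on a Weil--Petersson geodesic. Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{corD} are deduced in Section \ref{sec3}. The proof of Theorem \ref{thmC} is postponed to Section \ref{sec4}.

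Our metrics are far from having constant curvature, so Anderson's conjecture is not addressed here. Neither is the following.

\begin{question}
Is $(\star)$ locally generic near a hyperbolic metric? Is it locally generic for some negatively curved metrics on a manifold with $b_1\le 1$?
\end{question}

\section{From Diophantine foliations to fast growth}\label{sec1}

We replace the Diophantine form by a rational one, and then break the resulting fibration with a small oscillation of high frequency. For circle rotations and periodic points, this scheme and its version with parameters appear in Asaoka \cite{As} and Berger \cite{Be}. Lemmas \ref{tilt} and \ref{wiggle} realize its two steps by perturbations of the metric.

\subsection{Minimal forms}
Given a metric $g$ and a closed nowhere vanishing $1$-form $\omega$, put
\[
\nu=\frac{\omega^\sharp}{|\omega|},\qquad \Omega(g,\omega)=\iota_\nu\vol_g .
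\]
Then $d\Omega(g,\omega)=H\vol_g$, where $H=\dv\nu$ is the mean curvature of the leaves. So $\omega$ is $g$-minimal if and only if $\Omega(g,\omega)$ is closed. In that case $\Omega(g,\omega)$ is a calibration, and every closed leaf has least area in its homology class.

\begin{lemma}\label{tilt}
Let $\omega$ be $g$-minimal, with unit normal $\nu$, and let $\omega'$ be a closed $1$-form with $\omega'(\nu)>0$. Then
\[
T(g,\omega,\omega'):=g-\Big(\frac{\omega}{\omega(\nu)}\Big)^2+\Big(\frac{\omega'}{\omega'(\nu)}\Big)^2
\]
is a metric $g'$ such that $\Omega(g',\omega')=\Omega(g,\omega)$. In particular $\omega'$ is $g'$-minimal.
\end{lemma}

\begin{proof}
Put $\lambda=\omega'/\omega'(\nu)$ and let $(e_i)_{i<n}$ be a $g$-orthonormal basis of $\ker\omega$ at some point. The vectors $e_i-\lambda(e_i)\nu$ span $\ker\omega'$, and together with $\nu$ they form a $g'$-orthonormal basis. Hence $g'$ is positive definite, $\nu$ is the $g'$-unit normal to $\ker\omega'$, and $\vol_{g'}=\vol_g$.
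\end{proof}

Suppose that the class of a closed nowhere vanishing form $\omega$ is $c\kappa$, with $c>0$ and $\kappa\in H^1(M;\Z)$ primitive. Then $\omega=c\,d\theta$ for a submersion $\theta:M\to\R/\Z$. It is a fibration, and its fibers are connected because $\theta$ is onto on fundamental groups. If $\omega$ is $g$-minimal, all the fibers have the same area, which by the coarea formula equals
\begin{equation}\label{area}
\int_M d\theta\wedge\Omega(g,\omega).
\end{equation}
From now on, fibrations are taken with connected fibers.

\subsection{Strictly stable fibers}

\begin{lemma}\label{wiggle}
Let $\theta$ be a minimal fibration for $g$. Given $N\ge1$ and $\delta>0$, put
\[
\psi(t)=\delta\,(1-\cos 2\pi Nt),\qquad \tilde g=e^{2\psi\circ\theta}g .
\]
Then the $N$ fibers $\theta^{-1}(j/N)$ are strictly stable minimal hypersurfaces for $\tilde g$, with the same area as for $g$.
\end{lemma}

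\begin{proof}
The mean curvature of the fibers for $\tilde g$ is
\[
\tilde H=(n-1)\,e^{-\psi(\theta)}\,\psi'(\theta)\,|d\theta|_g .
\]
On $S=\theta^{-1}(j/N)$ we have $\psi=\psi'=0$, so $S$ is minimal and its area is unchanged. Let $J=-\Delta-|\II|^2-\mathrm{Ric}(\nu,\nu)$ be its Jacobi operator for $\tilde g$. The function $J\phi$ is the derivative of the mean curvature under a variation of normal speed $\phi$. The neighboring fibers form such a variation, with $\phi=1/|d\theta|_g>0$. Therefore
\[
J\phi=(n-1)\,\psi''(j/N)\,|d\theta|_g>0 .
\]
If $\phi_1>0$ is a first eigenfunction of $J$, with eigenvalue $\lambda_1$, then $\lambda_1\int_S\phi_1\phi=\int_S\phi_1J\phi>0$.
\end{proof}

By the implicit function theorem, a strictly stable minimal hypersurface persists under small perturbations of the metric, as a nearby normal graph which is again strictly stable. Hence the following sets of metrics are open (the second is defined for $n=3$):
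\[
\mathcal O(\ell,a)=\{g: N_g(A)\ge a\text{ for some }A<\ell\},\qquad
\mathcal O'(\gamma,a)=\{g: m_g(\gamma)\ge a\}.
\]

\subsection{A condition implying fast growth}
In this subsection $\omega$, $\cU$ and $g\mapsto f_g$ are as in Theorem \ref{thmC}, with $\cU$ open.

\begin{proposition}\label{dense}
Let $(g_p)_{p\in\B^k}$ be a smooth family in $\cU$. It is the limit as $j\to\infty$ of smooth families $(g^j_p)_p$ which have minimal fibrations $\theta^j_p$ depending smoothly on $p$. The area of the fibers of $\theta^j_p$ tends to infinity with $j$, uniformly in $p$.
\end{proposition}

\begin{proof}
By adding small harmonic forms to $\omega$, we obtain closed forms $\omega_j\to\omega$ with rational classes. Write $[\omega_j]=c_j\kappa_j$ with $c_j>0$ and $\kappa_j$ primitive. Then $c_j\to0$. Otherwise $\kappa_j$ would be constant along a subsequence, and all the periods of $\omega$ would be commensurable. Choose $\theta_j:M\to\R/\Z$ with $d\theta_j=\omega_j/c_j$.

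Put $\omega_p=\omega+df_{g_p}$ and $\omega^j_p=\omega_j+df_{g_p}$. These forms depend smoothly on $p$, and their difference is $\omega_j-\omega$. So for $j$ large, Lemma \ref{tilt} applies at every $p\in\B^k$. The families
\[
g^j_p=T(g_p,\omega_p,\omega^j_p)
\]
converge to $(g_p)_p$, and $\theta^j_p=\theta_j+f_{g_p}/c_j$ is a minimal fibration for $g^j_p$. By \eqref{area} and Lemma \ref{tilt}, its fibers have area $c_j^{-1}\int_M\omega^j_p\wedge\Omega(g_p,\omega_p)$. The integral converges uniformly in $p$ to $\int_M|\omega_p|\,\vol_{g_p}>0$.
\end{proof}

\begin{proposition}\label{generic}
For every sequence $(a_\ell)_\ell$ of positive integers, a generic smooth family $(g_p)_{p\in\B^k}$ in $\cU$ satisfies $\min_pN_{g_p}(\ell)\ge a_\ell$ for infinitely many $\ell$. If $n=3$ and the metrics of $\cU$ are negatively curved, it also satisfies $(\star)$.
\end{proposition}

\begin{proof}
For $L\ge1$, let $\mathcal G_L$ be the set of families in $\cU$ which, for some $\ell\ge L$, take all their values in $\mathcal O(\ell,a_\ell)$. It is open, since $\B^k$ is compact.

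To see that it is dense, approximate a given family by $(g^j_p)_p$ as in Proposition \ref{dense}. Fix an integer $\ell\ge L$ larger than the area of the fibers of $\theta^j_p$ for all $p$. Then apply Lemma \ref{wiggle} at every $p$, with $N=a_\ell$ and the same $\delta$. The resulting family takes its values in $\mathcal O(\ell,a_\ell)$, and it tends to $(g^j_p)_p$ as $\delta\to0$. So the first assertion holds on the generic set $\bigcap_L\mathcal G_L$.

Now let $n=3$ and assume negative curvature. The fibers of $\theta^j_p$ are incompressible and pairwise isotopic, and their genus $\gamma_j$ does not depend on $p$, as $\B^k$ is connected. For some $\varkappa>0$ and all large $j$, the metrics $g_p^j$ have curvature at most $-\varkappa$. By the Gauss equation and the Gauss--Bonnet formula, the fibers have area at most $4\pi(\gamma_j-1)/\varkappa$. Hence $\gamma_j\to\infty$. We conclude as before, with the sets $\mathcal O'(\gamma,a_\gamma)$ and with $N=a_{\gamma_j}$.
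\end{proof}

\section{A negatively curved model}\label{sec2}

The purpose of this section is to construct the metric that we will perturb.

\begin{proposition}\label{model}
The mapping torus of a pseudo-Anosov mapping class of a closed oriented surface $\Sigma$ of genus at least $2$ has a metric of negative sectional curvature for which all the fibers are minimal.
\end{proposition}

\subsection{The Weil--Petersson axis}
Let $\mathcal H$ be the space of metrics of curvature $-1$ on $\Sigma$. A symmetric $2$-tensor is \emph{TT} for $h\in\mathcal H$ if it is trace-free and divergence-free. On a surface, the covariant derivative of a TT tensor is totally symmetric. Also, a trace-free symmetric tensor $q$ satisfies $q^2=\frac12|q|^2h$, where $(q^2)_{ij}=q_{ik}q^k_j$. We use two known results.

\begin{itemize}
\item \cite[Chapter 2]{Tr}. The space $\mathcal H$ is a principal $\mathrm{Diff}_0(\Sigma)$-bundle over the Teichm\"uller space $\mathcal T$. A tangent vector at $h$ is, in a unique and smooth way, the $L^2$-orthogonal sum of a TT tensor and a Lie derivative $\mathcal L_Vh$. The Weil--Petersson norm of its projection to $\mathcal T$ is a fixed multiple of the $L^2$-norm of its TT part.
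\item Daskalopoulos--Wentworth \cite{DW}. A pseudo-Anosov mapping class preserves a complete Weil--Petersson geodesic of $\mathcal T$, and acts on it by a nontrivial translation.
\end{itemize}

Parametrize this geodesic at constant speed, so that pulling back by the mapping class is the translation $t\mapsto t+1$. Take a smooth lift $\hat h_t\in\mathcal H$, and let $\mathcal L_{V_t}\hat h_t$ be the second component of its velocity. Pulling $\hat h_t$ back by the isotopy generated by $-V_t$, we obtain a lift $h_t$ such that
\[
q_t:=\tfrac12\,\dot h_t\quad\text{is TT for } h_t .
\]
A lift with this property is determined by $h_0$, because hyperbolic metrics on $\Sigma$ have no nonzero Killing field. So if $\varphi$ is the representative of the mapping class with $h_1=\varphi^*h_0$, then
\begin{equation}\label{periodic}
h_{t+1}=\varphi^*h_t\quad\text{for all }t .
\end{equation}

With $\Delta=\tr\Hess$ the Laplacian of $h_t$, define $w_t$ by
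\[
(2-\Delta)\,w_t=|q_t|^2 .
\]
This function is familiar from the computation of the Weil--Petersson curvature \cite{Tr,Wo}. It is smooth on $\Sigma\times\R$ and satisfies $w_{t+1}=\varphi^*w_t$. Since $q_t\not\equiv0$, it is positive by the strong maximum principle.

\begin{lemma}\label{identity}
At every time, $\dot q-q^2+\Hess w=w\,h$.
\end{lemma}

\begin{proof}
We first show that $\dot q$ is $L^2$-orthogonal to the TT tensors. On short time intervals, $(h_t)$ minimizes the energy $\iint|\dot h|^2\,d\vol_{h_t}dt$ among paths in $\mathcal H$ with the same endpoints. Indeed, after normalizing the Weil--Petersson metric, the energy of a path is at least that of its projection, with equality for $(h_t)$. Consider a variation whose field $k_t$ is TT and supported in such an interval. Since $\dot h$ and $k$ are trace-free, the area form is stationary in both directions, and $\langle \dot h^2,k\rangle=0$. So the terms which come from differentiating the inner product vanish, both in the first variation and in the integration by parts. We get
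\[
0=\iint\langle\dot h,\dot k\rangle=-\iint\langle\ddot h,k\rangle ,
\]
which gives the orthogonality.

Next we differentiate $\tr q=0$ and $\dv q=0$ in $t$. The first identity gives $\tr\dot q=2|q|^2$. For the second, the symmetry of $\nabla q$ shows that the Christoffel symbols satisfy $\dot\Gamma^l_{ki}=\nabla_kq^l_i$. Hence
\begin{align*}
0&=(\dv\dot q)_i-2q^{jk}\nabla_kq_{ij}-h^{jk}\dot\Gamma^l_{ki}\,q_{lj}-h^{jk}\dot\Gamma^l_{kj}\,q_{il}\\
&=(\dv\dot q)_i-\nabla_i|q|^2-\tfrac12\nabla_i|q|^2 .
\end{align*}
So the trace-free tensor $b=\dot q-|q|^2h$ has divergence $\frac12d|q|^2$. On the other hand $\dv\Hess w=d\Delta w-dw$ in curvature $-1$. So the trace-free tensor $b'=\Hess w-\frac12(\Delta w)h$ has divergence $\frac12d(\Delta w-2w)=-\frac12d|q|^2$.

Thus $b+b'$ is TT. Both $b$ and $b'$ are orthogonal to the TT tensors, so $b+b'=0$. This reads
\[
\dot q+\Hess w=\big(|q|^2+\tfrac12\Delta w\big)h=\big(w+\tfrac12|q|^2\big)h=w\,h+q^2 . \qedhere
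\]
\end{proof}

\subsection{Curvature of the slow suspension}

\begin{proof}[Proof of Proposition \ref{model}]
For $\epsilon>0$, put $u=\epsilon^{-1}(1+\epsilon^2w)$ and $g=u^2dt^2+h_t$ on $\Sigma\times\R$. By \eqref{periodic}, this metric descends to the mapping torus $(x,t+1)\sim(\varphi(x),t)$. The fibers have unit normal $\nu=u^{-1}\partial_t$ and second fundamental form $\II=q/u$. This form is trace-free, so they are minimal.

Let $(e_1,e_2)$ be an orthonormal basis tangent to a fiber, and let $R$ be the curvature tensor, with $R(X,Y,Y,X)$ the sectional curvature of an orthonormal pair. We have $1/u=\epsilon-\epsilon^3w+O(\epsilon^5)$, with all derivatives. The Gauss, Codazzi and Riccati equations give, uniformly on the mapping torus,
\begin{align*}
R(e_1,e_2,e_2,e_1)&=-1-\det\II=-1+O(\epsilon^2),\\
|R(e_1,e_2,e_i,\nu)|&=|(\nabla_{e_1}\II)(e_2,e_i)-(\nabla_{e_2}\II)(e_1,e_i)|=O(\epsilon^3),\\
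R(\cdot,\nu,\nu,\cdot)&=-u^{-1}\partial_t\II+\II^2-u^{-1}\Hess u\\
&=-\epsilon^2(\dot q-q^2+\Hess w)+O(\epsilon^4).
\end{align*}
In the second line only the derivative of $1/u$ contributes, as $\nabla q$ is symmetric. By Lemma \ref{identity}, the last line equals $-\epsilon^2w\,h+O(\epsilon^4)$.

Any $2$-plane is represented by a unit bivector $x\,e_1\wedge e_2+Y\wedge\nu$, with $Y$ tangent to the fiber. Its sectional curvature is at most
\[
(-1+C\epsilon^2)\,x^2+C\epsilon^3|x|\,|Y|+(-\epsilon^2\min w+C\epsilon^4)\,|Y|^2 .
\]
Since $\min w>0$, this is negative when $\epsilon$ is small.
\end{proof}

\section{Proof of the main Theorems}\label{sec3}

We assume Theorem \ref{thmC} for the moment. It is applied through the following lemma.

\begin{lemma}\label{start}
If $b_1(M)\ge2$, a metric $g$ with a minimal fibration $\theta$ is a limit of metrics with a Diophantine minimal form.
\end{lemma}

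\begin{proof}
Choose two loops which are independent in $H_1(M;\R)$. The pair of periods along them is a surjective linear function on $H^1(M;\R)$, and Diophantine numbers are dense. So $d\theta$ is a limit of Diophantine forms $\omega$. By Lemma \ref{tilt}, such a form is minimal for $T(g,d\theta,\omega)$, which tends to $g$ as $\omega\to d\theta$.
\end{proof}

\subsection{Theorems \ref{thmA} and \ref{thmB}}
\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Since $M$ is hyperbolic, the fiber has genus at least $2$ and the monodromy is pseudo-Anosov \cite{Th}. Negative curvature is an open condition. So Proposition \ref{model} and Lemma \ref{start} give a negatively curved metric $g_0$ with a Diophantine minimal form $\omega$. Let $\cU$ be an open neighborhood of $g_0$ given by Theorem \ref{thmC}, small enough to consist of negatively curved metrics.

Every $g\in\cU$ has the minimal foliation $\ker(\omega+df_g)$. Its leaves are dense, as for any closed nowhere vanishing form whose group of periods is dense. This is Theorem \ref{thmB}(1). Theorem \ref{thmB}(2) is Proposition \ref{dense} with $k=0$, and Theorem \ref{thmA} is Proposition \ref{generic}.
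\end{proof}

\subsection{Corollary \ref{corD}}
\begin{proof}[Proof of Corollary \ref{corD}]
Assume (1). The fibration is minimal for some metric \cite{Su}. Lemma \ref{start} and Theorem \ref{thmC} give (2). Propositions \ref{dense} and \ref{generic} then give (3) and the last assertion.

Conversely, (2) or (3) provides a closed nowhere vanishing $1$-form, so $M$ fibers over the circle \cite{Ti}. Suppose that $b_1(M)=1$. Then every minimal form defines a minimal fibration. So it suffices to prove that the set $\mathcal F$ of metrics with a minimal fibration is nowhere dense.

Let $g\in\mathcal F$, and let $S$ be a fiber, of area $A$. The fibers of any fibration of $M$ are homologous to $\pm S$, since they generate $H_{n-1}(M;\Z)\simeq\Z$. Choose a closed ball $W$ with center $x$, disjoint from $S$, and a function $\chi\ge0$ equal to $0$ on $S$ and to $1$ on $W$. For $\delta>0$ put $g_\delta=(1+\delta\chi)^{2/(n-1)}g$.

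Suppose that $g^i\in\mathcal F$ converge to $g_\delta$, and let $S_i$ be the fiber through $x$ of a minimal fibration of $g^i$. By the monotonicity formula, $\area_g(S_i\cap W)\ge c$ for some $c>0$ independent of $i$. Since $S$ has least $g$-area in its homology class,
\[
\area_{g_\delta}(S_i)\ge\area_g(S_i)+c\delta\ge A+c\delta .
\]
But $S_i$ has least $g^i$-area in its class, so $\area_{g^i}(S_i)\le\area_{g^i}(S)\to A$. This contradicts $g^i\to g_\delta$. Hence no $g_\delta$ lies in the closure of $\mathcal F$. As $g_\delta\to g$ when $\delta\to0$, this closure has empty interior.
\end{proof}

\section{Persistence of Diophantine minimal foliations}\label{sec4}

We now prove Theorem \ref{thmC}. After multiplying $\omega$ by a constant, we can assume that $1$ and the Diophantine number $\alpha$ are periods of $\omega$. Put $F=\ker\omega$ and $r=\tau+1$. Using the metric $g_0$, define
\[
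Z=\frac{\omega^\sharp}{|\omega|^2},\qquad \mu=|\omega|\,\vol_{g_0}.
\]
We have $\omega(Z)=1$, and $\iota_Z\mu=\Omega(g_0,\omega)$ is closed. So the flow $(\phi_t)$ of $Z$ preserves $\omega$, $F$ and $\mu$.

We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\mu)$, $\|\cdot\|_s$ for the Sobolev norm of integer order $s$, and $|\cdot|_s$ for the $C^s$-norm. The restriction of $dv$ to $F$ is $d_Fv$, and $C^\infty_0$ is the space of smooth functions with zero $\mu$-mean. The constants $C$ may depend on the order of differentiation.

\medskip
\noindent\textbf{Plan of the proof.}
We have to solve $d\Omega(g,\omega+df)=0$. The linearized equation is elliptic only along the leaves.
\begin{enumerate}
\item We bound $v\circ\phi_a-v$ by $d_Fv$ when $a$ is a period of $\omega$.
\item With the Diophantine condition, we deduce bounds on the transverse derivative $Zv$, with a fixed loss of derivatives.
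\item We solve the linear equation with tame estimates. As in \cite{Mo}, this is done by elliptic regularization and energy estimates.
\item We apply the Nash--Moser theorem in the form given by Hamilton \cite{Ham}, which is also the form used in \cite{Ng}.
\end{enumerate}

\medskip
\noindent\textbf{Step 1: Returning to the same leaf.}

\begin{lemma}\label{return}
If $a$ is a period of $\omega$, there is $C$ such that $\|v\circ\phi_a-v\|_0\le C\|d_Fv\|_0$ for all $v\in C^\infty(M)$.
\end{lemma}

\begin{proof}
Fix $x\in M$ and a loop $c:[0,1]\to M$ based at $x$ with $\int_c\omega=-a$. Put $\sigma(s)=\int_{c|[0,s]}\omega$. The path $s\mapsto\phi_{-\sigma(s)}(c(s))$ is tangent to $F$ and joins $x$ to $\phi_a(x)$. So these two points lie on the same leaf. Hence $\phi_a(x)=\Psi(x)$, where $\Psi$ is a finite composition of time-one maps of vector fields tangent to $F$.

The flow of such a field $X$ preserves $\omega$, and $v\circ\exp X-v=\int_0^1(Xv)\circ\exp(tX)\,dt$. Therefore
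\[
\Psi^*\omega=\omega\quad\text{and}\quad\|v\circ\Psi-v\|_0\le C\|d_Fv\|_0 .
\]

The diffeomorphism $\chi=\Psi^{-1}\circ\phi_a$ fixes $x$ and preserves $\omega$. Take a small coordinate box $W\times I$ centered at $x$, with $W$ a ball of $\R^{n-1}$, in which $\omega=dt$. A smaller connected neighborhood $U_x$ of $x$ is sent by $\chi$ into this box, and $t\circ\chi=t$ on $U_x$. Let $\bar v(t)$ be the mean of $v$ on $W\times\{t\}$. The Poincar\'e inequality on $W$ gives $\|v-\bar v\|_{L^2(W\times I)}\le C\|d_Fv\|_0$. Since $\bar v\circ\chi=\bar v$ on $U_x$, we obtain
\[
\|v\circ\chi-v\|_{L^2(U_x)}\le C\|d_Fv\|_0 .
\]
As $v\circ\phi_a-v=(v\circ\Psi-v)\circ\chi+(v\circ\chi-v)$, the desired inequality holds with the left-hand norm taken on $U_x$. Finitely many sets $U_x$ cover $M$.
\end{proof}

\medskip
\noindent\textbf{Step 2: Small divisors.}

\begin{lemma}\label{divisors}
For all $v\in C^\infty(M)$ and $\xi\in C^\infty_0$,
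\begin{align}
\|Zv\|_0&\le C\big(\|d_Fv\|_0+\|d_FZ^rv\|_0\big),\label{strong}\\
|\langle v,\xi\rangle|&\le C\,\|d_Fv\|_0\,\|\xi\|_r .\label{weak}
\end{align}
\end{lemma}

\begin{proof}
We claim that for every $y\in\R$,
\begin{equation}\label{symbol}
|y|\le C\,(1+|y|^r)\,\big(|e^{iy}-1|+|e^{i\alpha y}-1|\big).
\end{equation}
Write $y=2\pi(j+\rho)$ with $j\in\Z$ and $|\rho|\le\frac12$. Then $|e^{iy}-1|\ge4|\rho|$, which settles the case $j=0$. If $j\ne0$, we have $|e^{i\alpha y}-1|\ge4(c|j|^{-\tau}-|\alpha\rho|)$ and $|j|\le|y|$. So $|\alpha|\,|e^{iy}-1|+|e^{i\alpha y}-1|\ge4c|y|^{-\tau}$, and \eqref{symbol} follows.

The operators $v\mapsto v\circ\phi_t$ form a strongly continuous unitary group of $L^2(\mu)$. By Stone's theorem it equals $e^{itD}$, where $D$ is self-adjoint and $iD=Z$ on smooth functions. We integrate the square of \eqref{symbol} against the spectral measure of $v$, and apply Lemma \ref{return} to $v$ and $Z^rv$, with the periods $1$ and $\alpha$. This gives \eqref{strong}.

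If we first divide \eqref{symbol} by $1+|y|^r$, we get $\|D(1+|D|^r)^{-1}v\|_0\le C\|d_Fv\|_0$. For smooth $\psi$ we have $\|(1+|D|^r)\psi\|_0\le C\|\psi\|_r$. Hence
\begin{equation}\label{dual}
|\langle Zv,\psi\rangle|\le C\,\|d_Fv\|_0\,\|\psi\|_r .
\end{equation}
Since $\xi$ has zero mean, the elliptic equation $\dv_\mu\nabla\zeta=\xi$ has a solution, and $Y=\nabla\zeta$ satisfies $\|Y\|_r\le C\|\xi\|_r$. Write $Y=Y_F+\omega(Y)Z$, with $Y_F$ tangent to $F$. Then
\[
\langle v,\xi\rangle=-\int_M(Y_Fv)\,\mu-\langle Zv,\omega(Y)\rangle ,
\]
and \eqref{weak} follows from \eqref{dual}.
\end{proof}

\medskip
\noindent\textbf{Step 3: The linear equation.}
For a smooth section $B$ of $S^2F\subset S^2TM$, put $L_Bv=\dv_\mu(B\,dv)$. Thus
\[
\langle L_Bv,\psi\rangle=-\int_MB(d_Fv,d_F\psi)\,\mu .
\]
Fix $K>1$. Let $\mathcal V$ be the open set of sections $B$ such that $|B|_1<K$ and all the eigenvalues of $B$ on $F^*$ exceed $1/K$.

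\begin{proposition}\label{linear}
For $B\in\mathcal V$, the operator $L_B$ is a bijection of $C^\infty_0$. The map $(B,\xi)\mapsto L_B^{-1}\xi$ is continuous, and for every $s\ge0$,
\begin{equation}\label{tame}
\|L_B^{-1}\xi\|_s\le C\big(\|\xi\|_{s+2r}+|B|_{s+r}\|\xi\|_r\big),
\end{equation}
where $C$ depends on $s$ but not on $B\in\mathcal V$ or $\xi\in C^\infty_0$.
\end{proposition}

\begin{proof}
Put $\Theta_m=\|\xi\|_{m+r}+|B|_m\|\xi\|_r$, which increases with $m$. Since $|B|_0$ is bounded, the interpolation inequalities for $C^s$-norms and Sobolev norms give
\begin{equation}\label{interp}
|B|_i\,\Theta_j\le C\,\Theta_{i+j}.
\end{equation}

For $0<\delta\le1$, the operator $L_B+\delta Z^2=\dv_\mu\big((B+\delta\,Z\otimes Z)\,d\,\cdot\,\big)$ is elliptic and symmetric, and its kernel consists of the constants. So there is a unique $v\in C^\infty_0$ with
\[
L_Bv+\delta Z^2v=\xi .
\]
We estimate $v$ with constants independent of $\delta$.

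\smallskip
\emph{Derivatives along $Z$.} The flow $\phi_t$ preserves $F$ and $\mu$. So the Lie derivatives $B^{(i)}=\mathcal L_Z^iB$ are sections of $S^2F$, and $ZL_B=L_BZ+L_{B^{(1)}}$. Hence
\[
(L_B+\delta Z^2)Z^mv=Z^m\xi-\sum_{j<m}\binom mj L_{B^{(m-j)}}Z^jv .
\]
Put $e_m=\|d_FZ^mv\|_0$ and take the inner product with $-Z^mv$. The left-hand side gives at least $e_m^2/K$. The function $Z^m\xi$ has zero mean, so \eqref{weak} applies to the first term on the right. We obtain
\[
e_m\le C\Big(\|\xi\|_{m+r}+\sum_{j<m}|B|_{m-j}\,e_j\Big).
\]
By induction and \eqref{interp}, $e_m\le C\Theta_m$ for every $m\ge 0$. Now apply \eqref{strong} to $Z^mv$. For $m=0$ this bounds the whole of $dv$, and so $v$ itself by the Poincar\'e inequality on $M$. Thus
\begin{equation}\label{Zbound}
\|Z^{m+1}v\|_0\le C\,\Theta_{m+r},\qquad\|v\|_1\le C\,\Theta_r .
\end{equation}

\smallskip
\emph{All derivatives.} The operator $E=L_B+Z^2$ is in divergence form and is uniformly elliptic for $B\in\mathcal V$. Differentiating $s+1$ times in charts and using the energy inequality, we get
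\[
\|v\|_{s+2}\le C\Big(\|Ev\|_s+\sum_{i=1}^{s+1}|B|_i\,\|v\|_{s+2-i}\Big).
\]
Here we used that $|B|_i$ is bounded below. By interpolation, the sum is at most $C(|B|_1\|v\|_{s+1}+|B|_{s+1}\|v\|_1)$. Since $|B|_1<K$, the first of these terms can be absorbed, by interpolating between $\|v\|_{s+2}$ and $\|v\|_1$. As $Ev=\xi+(1-\delta)Z^2v$, this yields
\begin{equation}\label{elliptic}
\|v\|_{s+2}\le C\big(\|\xi\|_s+\|Z^2v\|_s+|B|_{s+1}\|v\|_1\big).
\end{equation}

Furthermore, for every $\eta>0$,
\begin{equation}\label{mixed}
\|Z^2v\|_s\le\eta\,\|v\|_{s+2}+C_\eta\big(\|Z^{s+2}v\|_0+\|v\|_0\big).
\end{equation}
For a function supported in a flow box where $Z=\partial_{x_n}$, this follows from Plancherel's formula and Young's inequality
\[
\zeta_n^2\,(1+|\zeta|)^s\le\eta\,(1+|\zeta|)^{s+2}+C_\eta|\zeta_n|^{s+2},\qquad\zeta\in\R^n .
\]
In general we use a partition of unity. The commutators are bounded by $C_\eta\|v\|_{s+1}$, and we interpolate this norm between $\|v\|_{s+2}$ and $\|v\|_0$.

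We insert \eqref{mixed} in \eqref{elliptic}, with $\eta$ small. By \eqref{Zbound} and \eqref{interp}, we obtain $\|v\|_{s+2}\le C\Theta_{s+1+r}$. Together with \eqref{Zbound}, this shows that $\|v\|_s\le C\Theta_{s+r}$ for all $s\ge0$.

\smallskip
\emph{Conclusion.} Along a sequence $\delta\to0$, the functions $v$ converge in $C^\infty$ to a solution of $L_Bv=\xi$ which obeys the bound \eqref{tame}. If $v\in C^\infty_0$ and $L_Bv=0$, then $d_Fv=0$, and \eqref{weak} with $\xi=v$ gives $v=0$. So $L_B$ is bijective. Continuity follows from \eqref{tame} and the identity
\[
L_B^{-1}\xi-L_{B'}^{-1}\xi'=L_B^{-1}\big(\xi-\xi'+L_{B'-B}L_{B'}^{-1}\xi'\big). \qedhere
\]
\end{proof}

\medskip
\noindent\textbf{Step 4: The nonlinear equation.}
We use the following statement.

\begin{theorem}[Hamilton {\cite[II.3.1.1 and III.1.1.1]{Ham}}]\label{NM}
Let $P$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $DP(x)$ is bijective for every $x$, and that $(x,y)\mapsto DP(x)^{-1}y$ is continuous and tame. Then $P$ is locally invertible, and its local inverses are smooth.
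\end{theorem}

Spaces of smooth sections of vector bundles over $M$ are tame, and so is the direct summand $C^\infty_0$. The gradings by $C^s$-norms and by Sobolev norms are tamely equivalent. Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame maps \cite[II.1.3, II.2.2, II.2.3]{Ham}.

For $(g,f)$ close to $(g_0,0)$, with $f\in C^\infty_0$, define $Q(g,f)$ by
\[
d\Omega(g,\omega+df)=Q(g,f)\,\mu .
\]
By Stokes' formula $Q(g,f)\in C^\infty_0$, and $Q(g_0,0)=0$. The map $P(g,f)=(g,Q(g,f))$ is smooth tame and its derivative is triangular. So in order to apply Theorem \ref{NM}, it suffices to find a continuous tame inverse of $\partial_fQ$.

Let $\omega'$ be closed and nowhere vanishing, with unit normal $\nu$ for a metric $G$. The derivative of $d\Omega(G,\cdot)$ at $\omega'$ in the direction $dv$ is the $n$-form
\[
\Lambda(G,\omega')\,v=d\big(\iota_X\vol_G\big),\qquad X=\frac{\nabla v-dv(\nu)\,\nu}{|\omega'|_G}.
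\]
When $\omega'=\omega$, this reads
\[
\Lambda(G,\omega)\,v=(L_{B(G)}v)\,\mu,\qquad
B(G)=\frac{\vol_G}{\mu}\cdot\frac{G^{-1}-\nu\otimes\nu}{|\omega|_G}.
\]
Here $B(G)$ is a positive definite section of $S^2F$. We choose $K$ so that $B(g_0)\in\mathcal V$.

The case $\omega'=\omega+df$ reduces to this one. Put $\Phi_f(x)=\phi_{f(x)}(x)$. For $f$ small, this is a diffeomorphism isotopic to the identity. Since $\phi_t^*\omega=\omega$ and $\omega(Z)=1$, it satisfies
\begin{equation}\label{pullback}
\Phi_f^*\,\omega=\omega+df .
\end{equation}
Let $G=(\Phi_f^{-1})^*g$. For $(g,f)$ close to $(g_0,0)$ we have $B(G)\in\mathcal V$. By naturality,
\[
\Lambda(g,\omega+df)\,v=\Phi_f^*\big(\Lambda(G,\omega)(v\circ\Phi_f^{-1})\big).
\]
Given $\xi\in C^\infty_0$, define $\tilde\xi\in C^\infty_0$ by $\tilde\xi\,\mu=(\Phi_f^{-1})^*(\xi\mu)$. Then the equation $\partial_fQ(g,f)\,v=\xi$ is equivalent to $L_{B(G)}(v\circ\Phi_f^{-1})=\tilde\xi$. By Proposition \ref{linear}, it has a unique solution in $C^\infty_0$, namely
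\[
v=\big(L_{B(G)}^{-1}\tilde\xi\,\big)\circ\Phi_f\quad\text{minus its mean.}
\]
As a function of $(g,f,\xi)$, this is a composition of continuous tame maps, by \eqref{tame}.

Thus Theorem \ref{NM} applies. For $g$ close to $g_0$, define $f_g$ by $P^{-1}(g,0)=(g,f_g)$. This function depends smoothly on $g$, vanishes for $g=g_0$, and $\omega+df_g$ is $g$-minimal. The last assertion of Theorem \ref{thmC} is \eqref{pullback}. \qed

\end{document}
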